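\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Polynomial fundamental solutions and Legendre transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
G{\aa}rding found hyperbolic operators whose fundamental solution is a nonzero
polynomial throughout the interior of the propagation cone. We prove the
converse: every homogeneous hyperbolic operator with this property is a product
of powers of determinants of Euclidean Jordan algebras. It suffices to assume
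the property for one Riesz distribution and, for an irreducible symbol, only
near one ray of the leading wave front.

The same conclusion holds for every real form that is strictly log-concave at
one point and has a polynomial multiplicative Legendre transform. This answers
the question of Etingof, Kazhdan and Polishchuk in the definite case. It removes
both the hyperbolicity and the hypothesis on irreducible factors from a recent
theorem of Wei.
\end{abstract}

\noindent
{\small{\em Keywords}: hyperbolic polynomial; lacuna; Riesz distribution;
multiplicative Legendre transform; Cayley identity; symmetric cone.}

\section{Introduction}

A \emph{lacuna} of a homogeneous hyperbolic operator $p(\partial)$ with constant
coefficients is an open cone on which the fundamental solution is a polynomial.
Their theory was founded by Petrovsky \cite{petrovsky} and developed by Atiyah,
Bott and G{\aa}rding \cite{abg}; later work is surveyed in
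\cite{bv,vassiliev}. The largest possible lacunas inside the propagation cone
occur in G{\aa}rding's examples \cite{garding47}. For positive definite
Hermitian $r\times r$ matrices,
\begin{equation}\label{eq:garding}
 \det(x)^{-\alpha}=c_\alpha\int_{y>0}e^{-\operatorname{tr}xy}\det(y)^{\alpha-r}\,dy
 \qquad(\alpha>r-1),
\end{equation}
so the entire interior of the cone is a lacuna for every power of
$\det(\partial)$. Gindikin \cite{gindikin} extended such integrals to
homogeneous cones, where the integrand generally acquires a denominator.

Formula \eqref{eq:garding} keeps its shape for the determinant of any simple
Euclidean Jordan algebra \cite{fk}. We say that a real form $p$ on $\R^n$ is
\emph{of Jordan type} if there is a linear identification
$\R^n=J_1\oplus\dots\oplus J_l$ with a sum of such algebras for which
\begin{equation}\label{eq:jordan}
 p(x)=c\,\Delta_1(x^{(1)})^{k_1}\cdots\Delta_l(x^{(l)})^{k_l}.
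\end{equation}
Here $\Delta_i$ is the determinant of $J_i$, the $k_i$ are positive integers,
and $c\ne0$.

\begin{question}\label{q:lacuna}
Suppose that the propagation cone of $p(\partial)$ has nonempty interior and
that the fundamental solution is a nonzero polynomial there. Must $p$ be of
Jordan type?
\end{question}

The Petrovsky criterion does not readily decide this: it concerns the homology
of hyperplane sections of $\{p=0\}$, and no restriction is made here on the
singularities of that hypersurface. The closest result that we know is due to
Wei \cite{wei}. He obtains \eqref{eq:jordan} when the inverse Laplace transforms
of $p^{-\alpha}$ are asymptotic to powers of one fixed function along a sequence
$\alpha\to\infty$. Question~\ref{q:lacuna} concerns a single exponent, at which
the transform need not even be a measure.

For large $\alpha$ the inverse Laplace integral is governed by its critical
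point in the hyperbolicity cone. The critical value is described by the
\emph{multiplicative Legendre transform} $q$ of $p$, defined locally by
\begin{equation}\label{eq:legendre}
 q\bigl(\nabla\log p(x)\bigr)=\frac1{p(x)}.
\end{equation}
Etingof, Kazhdan and Polishchuk \cite[Section 3.4]{ekp} asked whether $p$ must
be a relative invariant of a prehomogeneous vector space when $q$ is a
polynomial too. This is true for cubics \cite{cs,ekp}, but the Clifford quartics
of Kogiso and Sato \cite{ks} show that it fails in general. Wei
\cite[Theorem 1.5]{wei} proved that $p$ is of Jordan type if it is complete,
hyperbolic and irreducible. He also covers reducible hyperbolic forms, provided
that every irreducible factor contributes a hypersurface to the boundary of the
hyperbolicity cone.

\begin{question}\label{q:ekp}
Suppose that the Hessian matrix of $-\log|p|$ is positive definite at one real
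point and that $q$ is a polynomial. Must $p$ be of Jordan type?
\end{question}

Both questions have affirmative answers. Section~\ref{sec:sym} reduces them to
showing that the inverse of this Hessian matrix has no poles. In
Section~\ref{sec:hyp} we settle Question~\ref{q:lacuna} in a stronger, local
form (Theorem~\ref{th:lacuna}) and list the operators that occur. In
Section~\ref{sec:lc} we settle Question~\ref{q:ekp} and classify the
corresponding Cayley identities (Theorem~\ref{th:ekp}). We do not classify
operators whose fundamental solution \emph{vanishes} inside the cone. That class
is strictly larger; see Example~\ref{ex:strong}.

\section{The symmetric case}\label{sec:sym}

Table~\ref{tbl} lists the simple Euclidean Jordan algebras, with some overlap in
low rank. Identify such an algebra with its dual by the trace form. We use the
following facts from \cite[Chapters III and VII]{fk}. First,
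$\nabla\log\Delta(x)=x^{-1}$, and
$\Delta(\partial)\Delta^{s+1}=b(s)\Delta^s$ for a polynomial $b$. Second, on the
open cone of squares the inverse Laplace transform of $\Delta^{-s}$ equals
\begin{equation}\label{eq:riesz}
 \gamma(s)\,\Delta(y)^{s-n/r},
\end{equation}
where $\gamma$ is entire and $\gamma(s)>0$ for $s>n/r-1$. We also use the
irreducibility of $\Delta$ \cite[Chapter VI]{jacobson}.

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
algebra & rank $r$ & dimension $n$ & $n/r$\\
\hline
real symmetric matrices & $r$ & $r(r+1)/2$ & $(r+1)/2$\\
complex Hermitian matrices & $r$ & $r^2$ & $r$\\
quaternionic Hermitian matrices & $r$ & $r(2r-1)$ & $2r-1$\\
octonionic Hermitian matrices & $3$ & $27$ & $9$\\
spin factor (Lorentz form) & $2$ & $n\ge3$ & $n/2$\\
\hline
\end{tabular}
\caption{The simple Euclidean Jordan algebras}\label{tbl}
\end{table}

Now let $p$ be any real form of degree $d\ge1$ on $\R^n$. Write $D_v$ for the
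derivative in the direction $v$, and put
\[
 \tau_p=\nabla\log p,\qquad H_p=-D^2\log p.
\]
These are rational and homogeneous of degrees $-1$ and $-2$. Euler's identity
gives $\ip{x}{\tau_p(x)}=d$ and $H_p(x)x=\tau_p(x)$. We call $(p,C)$ a
\emph{log-concave pair} if $C$ is a connected component of
$\{p\ne0\}\subset\R^n$ on which $p>0$ and $H_p$ is positive definite. The
\emph{open} dual cone is
\[
 C^*=\{y:\ip{x}{y}>0\text{ for all }x\in\overline C\setminus\{0\}\}.
\]
The next two lemmas are standard. We include proofs because hyperbolicity is not
assumed.

\begin{lemma}\label{lem:convex}
If $(p,C)$ is a log-concave pair, then $C$ is a convex cone, $\overline C$
contains no line, and $\tau_p\colon C\to C^*$ is a diffeomorphism. Moreover,
\begin{equation}\label{eq:tangent}
 p(x)\le p(z)\exp\bigl(\ip{x}{\tau_p(z)}-d\bigr)\qquad(x,z\in C).
\end{equation}
\end{lemma}

\begin{proof}
By homogeneity $C$ is a cone. The set of $(a,b)\in C\times C$ with
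$[a,b]\subset C$ is nonempty and open. It is also closed, since
$p\ge\min(p(a),p(b))$ on such a segment. Hence $C$ is convex. If $\overline C$
contained a line, so would $C$. The strictly concave function $\log p$ would
tend to $-\infty$ at one end of that line, which is impossible for a polynomial.

For $x,v\in C$, the function $\log p(x+sv)$ of $s\ge0$ is concave and tends to
$+\infty$, so $\ip{v}{\tau_p(x)}>0$. Since $\tau_p$ is a local diffeomorphism,
its image is open and therefore lies in $C^*$. For $y\in C^*$, the strictly
convex function $\ip{x}{y}-\log p(x)$ tends to $+\infty$ at $\partial C$ and at
infinity, so it has exactly one critical point. Thus $\tau_p$ is bijective.
Finally, \eqref{eq:tangent} is the tangent inequality for $\log p$ at $z$.
\end{proof}

Irreducible factors are always taken over $\R$ and normalized to be positive on
$C$. A point $\xi\in\partial C$ is a \emph{regular point} of the irreducible
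factor $f$ of $p$ if $f(\xi)=0$, $\nabla f(\xi)\ne0$, and no other irreducible
factor vanishes at $\xi$. We call $\nu=\nabla f(\xi)$ the \emph{normal} at
$\xi$. Following the terminology of \cite{wei}, we call $f$ \emph{visible} if it
has a regular point. All factors of a form of Jordan type are visible.

\begin{lemma}\label{lem:boundary}
Let $(p,C)$ be a log-concave pair.
\begin{enumerate}
\item[\rm(a)] Every point of $\partial C$ is a zero of a visible factor.
\item[\rm(b)] Let $\xi$ be a regular point of $f$. A polynomial that vanishes at
all regular points near $\xi$ is divisible by $f$.
\item[\rm(c)] The normal $\nu$ at $\xi$ is positive on $C$, and
$\{y\in\overline{C^*}:\ip{\xi}{y}=0\}=\R_{\ge0}\,\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
The common real zeros of two coprime polynomials form a set of dimension at most
$n-2$. Since $\partial C$ is a topological manifold of dimension $n-1$, the
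regular points are dense in it. This gives (a). Near a regular point $\xi$, the
set $C$ coincides with $\{f>0\}$ and $\partial C$ with the smooth hypersurface
$\{f=0\}$. The same dimension count gives (b). By convexity, the tangent
hyperplane is the unique supporting hyperplane at $\xi$. Together with
$\ip{\xi}{\nu}=0$, this gives (c).
\end{proof}

We shall recognize forms of Jordan type by the following criterion. It is a
relative of Casalis' theorem \cite{casalis} on exponential families with
homogeneous quadratic variance. As there, the idea is to extract linear
symmetries from a quadratic matrix function.

\begin{proposition}\label{prop:quad}
Let $(p,C)$ be a log-concave pair. If the entries of $H_p^{-1}$ are polynomials,
then $p$ is of Jordan type and $C$ is the corresponding symmetric cone.
\end{proposition}

\begin{proof}
The entries of $P=H_p^{-1}$ are quadratic forms. Fix $e\in C$ and choose
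coordinates with $H_p(e)=I$, so that $\tau_p(e)=e$. For $w\in\R^n$ define a
linear map $L_w$ by
\[
 L_wx=(D_eP)(x)\,w=(D_xP)(e)\,w=-(D_xH_p)(e)\,w.
\]
Then $\ip{L_wx}{z}=D_xD_wD_z\log p(e)$, so $L_w$ is symmetric. Also $L_we=2w$.
Differentiating $P\tau_p=x$ in the direction $e$ gives $(D_eP)\tau_p=2e$. Hence
$\ip{L_wx}{\tau_p(x)}=2\ip{w}{e}$, and so
\begin{equation}\label{eq:invariant}
 p\bigl(\exp(L_w)x\bigr)=\exp\bigl(2\ip{w}{e}\bigr)\,p(x).
\end{equation}

Let $G$ be the group generated by the maps $\exp L_w$. It is connected and
closed under transposition. By \eqref{eq:invariant} it acts on $C$ by isometries
of the Riemannian metric $H_p$. Since $L_we=2w$, the orbit $Ge$ contains a
metric ball about $e$, and hence a ball of the same radius about each of its
points. The orbit is thus open and closed in $C$, so $Ge=C$. Furthermore
$\tau_p(ge)=(g^{T})^{-1}e$ for $g\in G$, whence $C^*=\tau_p(C)=C$. Thus $C$ is
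homogeneous and self-dual.

By the Koecher--Vinberg theorem \cite[Section III.3]{fk}, $C$ is the open cone
of squares of a Euclidean Jordan algebra $J=\bigoplus J_i$. The multiplication
operators of $J$ are exactly the symmetric elements of the Lie algebra of
$\operatorname{Aut}(C)$. They form a space of dimension $n$, so they are the
$L_w$. Evaluating \eqref{eq:invariant} at the unit of $J$ gives
$p(\exp a)=p(1)\exp\chi(a)$ with $\chi$ linear. By analytic continuation this
holds for all $a\in J\otimes\mathbb C$.

Every invertible $x\in J\otimes\mathbb C$ has a logarithm in the associative
algebra $\mathbb C[x]$. Hence all complex zeros of $p$ are zeros of
$\prod\Delta_i$. The Nullstellensatz gives \eqref{eq:jordan}, and $k_i\ge1$
because $H_p$ is nondegenerate.
\end{proof}

\section{The hyperbolic case}\label{sec:hyp}

Let $p$ be hyperbolic and positive on its hyperbolicity cone $C$. By
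\cite{garding59}, $C$ is a convex component of $\{p\ne0\}$, and for $x\in C$ and
$v\in\R^n$ there are real numbers $\lambda_j$ with
$p(x+sv)=p(x)\prod_j(1+s\lambda_j)$. Consequently,
\begin{equation}\label{eq:roots}
 \ip{v}{\tau_p(x)}=\sum_j\lambda_j,\qquad \ip{H_p(x)v}{v}=\sum_j\lambda_j^2.
\end{equation}
We assume that $p$ is \emph{complete}: $\overline C$ contains no line, or
equivalently $C^*$ is nonempty. Then $(p,C)$ is a log-concave pair by
\eqref{eq:roots}.

For $\alpha>0$, the \emph{Riesz distribution} $E_\alpha$ is the inverse Laplace
transform of $p^{-\alpha}$. It is supported in the propagation cone
$\overline{C^*}$ and is homogeneous of degree $d\alpha-n$. For each $x\in C$ and
each test function $\phi$,
\begin{equation}\label{eq:inversion}
 E_\alpha(\phi)=\frac1{(2\pi)^n}\int_{\R^n}p(x+iv)^{-\alpha}
 \int_{\R^n}e^{\ip{x+iv}{y}}\phi(y)\,dy\,dv;
\end{equation}
see \cite{abg,garding51}. The fundamental solution of $p(\partial)^j$ is $E_j$.
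By \eqref{eq:roots},
\begin{equation}\label{eq:modulus}
 |p(x+iv)|\ge p(x)\bigl(1+\ip{H_p(x)v}{v}\bigr)^{1/2}\ge p(x).
\end{equation}

Two examples explain the hypotheses of the theorem below.

\begin{example}\label{ex:strong}
Let $p=x_1(x_1x_2-|u|^2)$ with $u\in\R^4$. A Gaussian integration gives
\[
 \frac1p=\frac1{\pi^2}\int_0^\infty\!\!\int_{\R^4}
 e^{-s(x_1|w|^2+2\ip{u}{w}+x_2)}\,s^2\,dw\,ds.
\]
Thus $E_1$ is a measure on $\partial C^*$ and vanishes on $C^*$. The factor
$x_1$ is not visible, so $p$ is not of Jordan type. The zero polynomial must
therefore be excluded in Question~\ref{q:lacuna}. Operators of this kind belong
to the theory of Vainberg and Gindikin \cite{vg}.
\end{example}

\begin{example}
For $p=x_1x_2(x_1+x_2)$ we have $E_1=\min(y_1,y_2)$ on the positive quadrant.
This is a nonzero polynomial near each boundary ray, but the two polynomials
differ. Again $p$ is not of Jordan type.
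\end{example}

For a real polynomial $S$ and $t>0$, put
$S^{[t]}=\operatorname{sgn}(S)\,|S|^t$.

\begin{theorem}\label{th:lacuna}
Let $p$ be complete and hyperbolic, and let $\alpha>0$. Let $N$ be an open cone,
not necessarily connected, that contains the normal at one regular point of each
visible factor of $p$. Suppose that
\[
 E_\alpha=S^{[t]}\quad\text{on }N\cap C^*
\]
for some nonzero polynomial $S$ and some $t>0$. Then $p$ is of Jordan type, and
$C$ is the corresponding symmetric cone.
\end{theorem}

The choice $N=\R^n$, $\alpha=t=1$ answers Question~\ref{q:lacuna}. If $p$ is
irreducible, $N$ may be an arbitrarily thin cone around a single normal. Nothing
is assumed about the behaviour of $E_\alpha$ on $\partial C^*$.

Let $f_1,\dots,f_l$ be the distinct visible factors, and write
\[
 f=f_1\cdots f_l,\qquad m=\deg f,\qquad p=p_0f_1^{k_1}\cdots f_l^{k_l},
\]
where no $f_i$ divides $p_0$. By Lemma~\ref{lem:boundary}(a), $f$ vanishes on
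$\partial C$. So $f$ is complete and hyperbolic with the same cone $C$. The
proof measures $E_\alpha$ in the geometry of $f$ rather than that of $p$, which
keeps $p_0$ out of all denominators. Until its end we write $\tau=\tau_f$ and
$H=H_f$, and we put
\[
 B_x=\{\tau(x)+H(x)^{1/2}u:|u|\le\tfrac12\}\qquad(x\in C).
\]
Part (a) of the next lemma and the inclusion in part (b) are the familiar
ellipsoid estimates for hyperbolic barriers; compare \cite{guler}.

\begin{lemma}\label{lem:ellipsoid}
\begin{enumerate}
\item[\rm(a)] The matrix $H(x)^{-1}$ is bounded on bounded subsets of $C$.
\item[\rm(b)] We have $B_x\subset C^*$. If $\xi$ is a regular point whose normal
lies in $N$, then $B_x\subset N$ for all $x\in C$ sufficiently close to $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use \eqref{eq:roots} for $f$. Choose $y_0\in C^*$ with $|z|\le\ip{z}{y_0}$
for all $z\in C$. If $\ip{H(x)v}{v}<1$, then all $|\lambda_j|<1$, so
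$x\pm v\in C$. It follows that $2|v|\le|x+v|+|x-v|\le2\ip{x}{y_0}$, which proves
(a).

If $v\in\overline C$, then all $\lambda_j\ge0$, and so
$|H(x)^{1/2}v|\le\ip{v}{\tau(x)}$. Therefore
\[
 \tfrac12\ip{v}{\tau(x)}\le\ip{v}{y}\le\tfrac32\ip{v}{\tau(x)}
 \qquad(y\in B_x,\ v\in\overline C).
\]
In particular $B_x\subset C^*$, and $\ip{x}{y}\le3m/2$ on $B_x$. Fix $e\in C$.
As $x\to\xi$ we have $\ip{e}{\tau(x)}=D_ef(x)/f(x)\to\infty$, because
$D_ef(\xi)>0$. For $y\in B_x$, the points $y/\ip{e}{y}$ lie in a compact section
of $\overline{C^*}$, and all their limit points as $x\to\xi$ are orthogonal to
$\xi$. By Lemma~\ref{lem:boundary}(c), the only such limit point is
$\nu/\ip{e}{\nu}\in N$. This proves (b).
\end{proof}

\begin{lemma}\label{lem:bound}
Under the hypotheses of Theorem~\ref{th:lacuna}, there is a constant $c$ such
that
\[
 \Phi(x):=|S(\tau(x))|^t\,\bigl(\det H(x)\bigr)^{1/2}\,p(x)^\alpha\le c
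\]
for all $x\in C$ with $B_x\subset N$.
\end{lemma}

\begin{proof}
There are test functions $\psi_1,\dots,\psi_M$, supported in $|u|<1/2$, such
that
\begin{equation}\label{eq:test}
 |T(0)|^t\le\max_j\Bigl|\int T^{[t]}(u)\,\psi_j(u)\,du\Bigr|
\end{equation}
for every real polynomial $T$ with $\deg T\le\deg S$. Indeed, both sides are
homogeneous of degree $t$ in $T$, so we may restrict $T$ to the unit sphere of
this finite-dimensional space. For each such $T$ some test function gives strict
inequality, and it continues to do so near $T$. Compactness leaves finitely many
test functions.

Let $\psi$ be one of the $\psi_j$. Put $T(u)=S(\tau+H^{1/2}u)$ and
\[
 \phi(y)=(\det H)^{-1/2}\,\psi\bigl(H^{-1/2}(y-\tau)\bigr),
\]
with $\tau$ and $H$ evaluated at $x$. Since $\phi$ is supported in
$B_x\subset N\cap C^*$, we have $E_\alpha(\phi)=\int T^{[t]}\psi$. Now apply
\eqref{eq:inversion} at the same point $x$, use \eqref{eq:modulus} and
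$\ip{x}{\tau}=m$, and substitute $w=H^{1/2}v$. With $a=H^{1/2}x$ this gives
\[
 |E_\alpha(\phi)|\le\frac{e^m}{(2\pi)^n\,p(x)^\alpha(\det H)^{1/2}}
 \int_{\R^n}\Bigl|\int e^{\ip{a+iw}{u}}\psi(u)\,du\Bigr|\,dw.
\]
Here $|a|^2=\ip{Hx}{x}=m$. The functions $e^{\ip{a}{u}}\psi(u)$ thus form a
bounded family in the Schwartz space, and the last integral is bounded
independently of $x$. The lemma follows from \eqref{eq:test}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lacuna}]
The cone $N\cap C^*$ is open and nonempty, and $E_\alpha$ is homogeneous. Hence
$S$ is a form with $t\deg S=d\alpha-n$. It follows that $\Phi$ is homogeneous of
degree
\[
 -t\deg S-n+d\alpha=0.
\]
The rational functions $S(\tau)$ and $\det H$ are nonzero, the first because
$\tau$ has open image. Their denominators divide powers of $f$. So
\[
 S(\tau)=A\prod_if_i^{-a_i},\qquad \det H=B\prod_if_i^{-b_i},
\]
where $a_i,b_i$ are integers and $A,B$ are forms divisible by no $f_i$. On $C$
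we get
\[
 \Phi=|A|^t\,|B|^{1/2}\,p_0^\alpha\prod_if_i^{c_i},
 \qquad c_i=\alpha k_i-ta_i-b_i/2.
\]
By Lemmas~\ref{lem:ellipsoid}(b) and~\ref{lem:bound}, $\Phi$ is bounded near
some regular point of $f_i$. By Lemma~\ref{lem:boundary}(b), arbitrarily close
to it there are regular points of $f_i$ at which $ABp_0\ne0$. Therefore
$c_i\ge0$. Comparing degrees, we find
\[
 0=t\deg A+\tfrac12\deg B+\alpha\deg p_0+\sum_ic_i\deg f_i.
\]
Every term is non-negative, so $B$ and $p_0$ are constant.

By Cramer's rule, the denominators of the entries of $H^{-1}$ now divide powers
of $f$. If $f_i$ occurred in a reduced denominator, that entry would be
unbounded near some regular point of $f_i$, again by
Lemma~\ref{lem:boundary}(b). This contradicts Lemma~\ref{lem:ellipsoid}(a).
Hence $H^{-1}$ is polynomial, and Proposition~\ref{prop:quad} applies to
$(f,C)$. Since $p$ and $f$ have the same irreducible factors, $p$ is of Jordan
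type too.
\end{proof}

\begin{corollary}\label{cor:list}
Let $p$ be complete and hyperbolic. Write $n_i$ and $r_i$ for the dimension and
rank of $J_i$ in \eqref{eq:jordan}.
\begin{enumerate}
\item[\rm(a)] For $\alpha>0$, the distribution $E_\alpha$ is a nonzero
polynomial on $C^*$ if and only if $p$ is of Jordan type, with cone of squares
$\overline C$, and every $k_i\alpha-n_i/r_i$ is a non-negative integer.
\item[\rm(b)] The cone $C^*$ is a lacuna for all powers of $p(\partial)$ if and
only if $p$ is of Jordan type, with cone of squares $\overline C$, and every
$n_i/r_i$ is an integer. It suffices to test one power greater than $n$.
\end{enumerate}
\end{corollary}

\begin{proof}
For a form of Jordan type, $E_\alpha$ is a tensor product. So (a) follows from
Theorem~\ref{th:lacuna} and \eqref{eq:riesz}. If $j>n$, then $E_j$ is a
continuous function by \eqref{eq:inversion} and \eqref{eq:modulus}, so it cannot
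vanish identically on $C^*$. Now (b) follows from (a) and
$E_{j-1}=p(\partial)E_j$.
\end{proof}

By Table~\ref{tbl}, the condition in (b) excludes exactly the real symmetric
determinants of even size and the Lorentz forms in an odd number of variables.
We also obtain a converse to the gamma integral \eqref{eq:garding}, with no
assumption of hyperbolicity or homogeneity of the cone.

\begin{corollary}
Let $\Omega\subset\R^n$ be a nonempty open convex cone whose closure contains no
line. Let $S$ and $p$ be forms that are positive on $\Omega$ and $\Omega^*$,
respectively. If
\[
 \int_\Omega e^{-\ip{x}{y}}S(y)^t\,dy=p(x)^{-\alpha}\qquad(x\in\Omega^*)
\]
for one pair $t,\alpha>0$, then $\Omega$ is symmetric and $p$ is of Jordan type.
\end{corollary}

\begin{proof}
A polynomial with a completely monotone negative power on $\Omega^*$ has no
zeros in $\Omega^*+i\R^n$ \cite[Corollary 2.3]{ss}. Being homogeneous, $p$ is
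therefore hyperbolic, with cone $C\supset\Omega^*$. On $\Omega^*$, the matrix
$\alpha H_p$ is the covariance matrix of a probability density. It is thus
positive definite, and $p$ is complete by \eqref{eq:roots}. Uniqueness of the
Laplace transform gives $E_\alpha=S^t1_\Omega$. This distribution is supported
in $\overline{C^*}\subset\overline\Omega$, so $C^*=\Omega$, and
Theorem~\ref{th:lacuna} applies.
\end{proof}

In particular, taking $S=1$, only symmetric cones have a Koszul--Vinberg
characteristic function that is a negative power of a polynomial.

\section{The log-concave case}\label{sec:lc}

We turn to Question~\ref{q:ekp}. The first example below shows that its
convexity hypothesis is much weaker than hyperbolicity. The second shows that
rationality of $q$ would not be enough.

\begin{example}
For small $\varepsilon>0$, the form $p=x_1^2x_2^2+\varepsilon(x_1^4+x_2^4)$ has
$H_p(1,1)$ positive definite, although its only real zero is the origin.
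\end{example}

\begin{example}
The form $p=x_1(x_1x_2-x_3^2)$ is complete and hyperbolic but not of Jordan
type. Its multiplicative Legendre transform is
$(4y_1y_2-y_3^2)^2/(64y_2)$.
\end{example}

\begin{theorem}\label{th:ekp}
Let $p$ be a real form of degree $d$ on $\R^n$. Suppose that $p(e)>0$ and that
$H_p(e)$ is positive definite for some $e\in\R^n$. The following are equivalent.
\begin{enumerate}
\item[\rm(i)] The form $p$ is of Jordan type.
\item[\rm(ii)] There is a Cayley identity $Q(\partial)p^{s+1}=b(s)p^s$,
$s=0,1,2,\dots$, with a nonzero form $Q$ of degree $d$ and scalars $b(s)$.
\item[\rm(iii)] There is a polynomial $q$ satisfying \eqref{eq:legendre}.
\end{enumerate}
\end{theorem}

\begin{proof}
If (i) holds, then (ii) holds with $Q=\prod\Delta_i^{k_i}$, in coordinates
orthonormal for the trace form. If (ii) holds, then $p^{-s}Q(\partial)p^{s+1}$
is a polynomial in $s$ whose coefficients do not depend on $x$. The coefficient
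of $s^d$ is $p\,Q(\tau_p)$, which is nonzero because $\tau_p$ is open near $e$.
This gives (iii).

Assume (iii). Since $\tau_p$ is open near $e$, the polynomial $q$ is a real form
of degree $d$. We show that $p$ belongs to a log-concave pair and, by induction
on $n$, that $H_p^{-1}$ is polynomial. Proposition~\ref{prop:quad} then gives
(i).

\medskip\noindent
\emph{Step 1: the dual cones.}
Differentiating $\log q(\tau_p)=-\log p$ gives
$H_p\,\tau_q(\tau_p)=\tau_p=H_px$. Hence $\tau_q(\tau_p(x))=x$ near $e$. This
identity extends to all of $\{p\ne0\}$, where $q(\tau_p)=1/p\ne0$. Another
differentiation shows that $H_p$ is invertible there, with
\begin{equation}\label{eq:inverse}
 H_p(x)^{-1}=H_q(\tau_p(x))=xx^T-p(x)\,(D^2q)(\tau_p(x)).
\end{equation}
So $H_p$ is positive definite on the whole component $C$ of $\{p\ne0\}$
containing $e$, and $(p,C)$ is a log-concave pair. By Lemma~\ref{lem:convex},
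$q>0$ and $H_q$ is positive definite on $C^*$, and
\begin{equation}\label{eq:young}
 p(x)\,q(y)\le\exp(\ip{x}{y}-d)\qquad(x\in C,\ y\in\overline{C^*}).
\end{equation}

For $y\in\partial C^*$, choose $v\in\overline C\setminus\{0\}$ with
$\ip{v}{y}=0$. The polynomial $p(e+sv)$ is nonconstant and positive for $s\ge0$,
so it tends to infinity. Then \eqref{eq:young} forces $q(y)=0$. Thus $(q,C^*)$
is also a log-concave pair, and the roles of $p$ and $q$ are symmetric.

\medskip\noindent
\emph{Step 2: a factor of least multiplicity.}
Let $k$ be the least multiplicity among all visible factors of $p$ and of $q$.
We make the following claim.

\emph{If a visible factor $f$ of $p$ has multiplicity $k$, then $q=g^kq_1$ for a
visible factor $g$ of multiplicity $k$, and}
\begin{align}
 D_\nu^2g&=0&&\text{for the normal $\nu$ at every regular point of $f$},
 \label{eq:affine}\\
 \ip{\nabla f(x)}{\nabla q_1(y)}&=0&&\text{for all $x,y$}.\label{eq:orth}
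\end{align}

To prove it, let $\xi$ be a regular point of $f$ with normal $\nu$. Write
$\deg_\nu h$ for the degree in $s$ of $h(y+s\nu)$, with $y$ generic. This degree
is additive on products. As $s\to\infty$, we have $p(\xi+e/s)\sim cs^{-k}$ with
$c>0$, while $\ip{\xi+e/s}{y+s\nu}$ stays bounded. So \eqref{eq:young} gives
$q(y+s\nu)=O(s^k)$ for every $y\in C^*$. That is,
\[
 \deg_\nu q\le k.
\]
On the other hand, the line $y+\R\nu$ must leave $C^*$. By
Lemma~\ref{lem:boundary}(a) it meets the zero set of a visible factor $g$ of
$q$. Thus $\deg_\nu g\ge1$, and $g$ has multiplicity at least $k$. By
additivity, its multiplicity is exactly $k$, and
\[
 \deg_\nu g=1,\qquad \deg_\nu(q/g^k)=0.
\]

So far $g$ may depend on $\xi$. Let $Z_g$ be the set of regular points that lead
to $g$. For at least one $g$, every polynomial vanishing on $Z_g$ is divisible
by $f$. Otherwise a product of finitely many polynomials not divisible by $f$
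would contradict Lemma~\ref{lem:boundary}(b). Fix such a $g$. For each $y$, both
\[
 \ip{D^2g(y)\nabla f(x)}{\nabla f(x)}\quad\text{and}\quad
 \ip{\nabla f(x)}{\nabla q_1(y)}
\]
are divisible by $f(x)$. The first divisibility gives \eqref{eq:affine}. The
second polynomial has smaller degree in $x$ than $f$, so it is zero. This proves
the claim.

\medskip\noindent
\emph{Step 3: splitting the variables.}
The claim also holds with $p$ and $q$ interchanged. Hence $p$ does have a
visible factor $f$ of multiplicity $k$. Take $g$ and $q_1$ as above, and apply
the interchanged claim to $g$. It gives $p=\tilde f^kp_1$, with $\tilde f$
irreducible and
\begin{equation}\label{eq:orth2}
 \ip{\nabla p_1(x)}{\nabla g(y)}=0\qquad\text{for all }x,y.
\end{equation}
A factor of a polynomial that is constant in some direction is constant in that
direction too. So \eqref{eq:orth2} holds for every factor of $p_1$. It fails for
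$f$, because $\deg_\nu g=1$ for the normals at points of $Z_g$. Therefore
$\tilde f=f$, up to a scalar.

Let $W$ be the span of all values of $\nabla f$, and $V$ the span of all values
of $\nabla g$. By \eqref{eq:orth} and \eqref{eq:orth2},
\[
 \tau_q=k\tau_g+\tau_{q_1}\in V+W^\perp,\qquad
 \tau_p=k\tau_f+\tau_{p_1}\in W+V^\perp.
\]
The images of both maps contain open sets, so $\R^n=V\oplus W^\perp$. Take
coordinates $x=(x',x'')$ adapted to this sum, and dual coordinates
$y=(y',y'')$. Then
\[
 p=f(x')^kp_1(x''),\qquad q=g(y')^kq_1(y''),
\]
and \eqref{eq:legendre} becomes
\[
 \bigl(f\cdot g(k\tau_f)\bigr)^k\cdot\bigl(p_1\cdot q_1(\tau_{p_1})\bigr)=1.
\]
The two factors depend on different variables, so each is constant. If there are
any variables $x''$, then $p_1$ satisfies our hypotheses in fewer than $n$
variables. By induction $H_{p_1}^{-1}$ is polynomial.

\medskip\noindent
\emph{Step 4: absence of poles.}
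Since $H_p=kH_f\oplus H_{p_1}$, it remains to treat $f$ as a form in $x'$.
Rescale $g$ so that $g(\tau_f)=1/f$. By \eqref{eq:inverse},
\[
 H_f^{-1}=x'x'^T-f\cdot(D^2g)(\tau_f).
\]
The denominator of each entry is a power of $f$. Let $\xi$ be any regular point
of $f$, with normal $\nu$, and put $x=\xi+se$. As $s\to0$,
\[
 f(x)=O(s),\qquad \tau_f(x)=\frac{\nu}{s\ip{e}{\nu}}+O(1).
\]
By \eqref{eq:affine}, the entries of $D^2g$ are affine along $\nu$, so
$(D^2g)(\tau_f(x))=O(1/s)$. Thus $H_f^{-1}$ stays bounded as $s\to0$. By
Lemma~\ref{lem:boundary}(b), $f$ cannot occur in a reduced denominator. Hence
$H_f^{-1}$ is polynomial, and the induction is complete.
\end{proof}

\begin{remark}
Forms of Jordan type are relative invariants of prehomogeneous vector spaces. So
Theorem~\ref{th:ekp} answers the question of \cite{ekp} affirmatively for every
real form that is strictly log-concave at some point, and in particular for
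every complete hyperbolic form. For any real counterexample, such as those of
\cite{ks}, the matrix $H_p$ is indefinite at every real point with $p\ne0$.
Indeed, it is invertible and $\ip{H_px}{x}=d>0$. The classification in this
indefinite case is not addressed here.
\end{remark}

\end{document}
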